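\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\pts}{\mathcal P}
\newcommand{\bis}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\gc}{\operatorname{gcd}}

\begin{document}

\title{Distinct perpendicular bisectors, up to a factor $2^{O(\log^* n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $n$ points in the plane, at most half of which lie on any one line or circle, determine at least $n^2/2^{O(\log^* n)}$ distinct perpendicular bisectors.
This proves a conjecture of Lund, Sheffer, and de Zeeuw up to a factor that grows more slowly than every fixed iterate of the logarithm.
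The previous bound was $n^{3/2}$, up to a logarithmic factor.

The proof is arithmetic. A pair of points that shares its bisector with many other pairs has a large greatest common divisor, in the sense of heights, and we show that this cannot be the case for typical pairs.
\end{abstract}

\section{Introduction}

A recurring question in discrete geometry is how few objects of a given kind can be determined by $n$ points in the plane.
For distances, Guth and Katz \cite{GK} found the answer up to a logarithmic factor.
For lines, Beck \cite{Beck} showed that there are $\Omega(n^2)$ unless almost all of the points are collinear.

This paper concerns the set $\bis$ of perpendicular bisectors of pairs from an $n$-point set $\pts$.
Equally spaced points on a line or circle give $|\bis|=O(n)$.
Lund, Sheffer, and de Zeeuw \cite{LSZ} conjectured that lines and circles are the only obstruction to an analog of Beck's theorem.

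\begin{conjecture}\label{conj}
Let $\delta>0$. If no line or circle contains $(1-\delta)n$ points of $\pts$, then $|\bis|=\Omega_\delta(n^2)$.
\end{conjecture}

When no line or circle contains more than $m$ points, they proved $|\bis|=\Omega(\min\{m^{-2/5}n^{8/5-\eps},n^2/m\})$.
Under the hypothesis of the conjecture, Lund \cite{Lund} obtained $\Omega(n^{52/35-\eps})$, and Lund and Petridis \cite{LP} improved this to $n^{3/2}$ up to a logarithmic factor.

Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to reach a number at most $1$.
We prove the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $\delta>0$, if no line or circle contains $(1-\delta)n$ points of $\pts$, then
$$|\bis|=\Omega_\delta\left(n^2/C^{\log^*n}\right).$$
\end{theorem}

We have not been able to remove the factor $C^{\log^*n}$, so Conjecture \ref{conj} itself remains open.
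The same argument bounds the number of reflections that are partial symmetries of $\pts$.

\begin{theorem}\label{thm:rich}
There are absolute constants $C,c>0$ with the following property.
Let $k\ge1$, and let $\Pi_k$ be the set of pairs of points of $\pts$ that lie on no line or circle containing at least $nk^{-1/10000}$ points of $\pts$.
At most $C^{\log^*n}n^2/k^{1+c}$ lines are the perpendicular bisector of $k$ or more pairs of $\Pi_k$.
\end{theorem}

The earlier bounds come from the bisector energy, which is the second moment of the number of pairs per bisector.
We keep Lund's idea of discarding the pairs on heavy circles, but we bound a moment of order only slightly greater than one.

Our starting point is the method of the recent proof of the weak pinned distance conjecture \cite{OAI}.
From that paper we take the use of the coordinates $z,\bar z$ at all places of a number field, the nested random grids that turn the product formula into a statement about cells, the resulting variance estimate, and the division into bounded and unbounded scales.
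For bisectors, the error term in the variance estimate is a greatest common divisor of $a-b$ and $\bar a-\bar b$ (compare \cite{Sil}).

The main new idea is to bound this error locally.
Pairs with a common bisector form a configuration whose height may be far smaller than that of $\pts$.
We use heights to define a metric on pairs, and show that in an extremal counterexample the balls of this metric grow rapidly.
Inside these balls we apply versions of Gallagher's larger sieve \cite{Gal} and of the method of Bombieri and Pila \cite{BP}.
A Sylvester--Gallai type argument shows that growth is needed only up to size $(\log n)^{O(1)}$.
So we lose a constant factor each time $n$ is replaced by $(\log n)^{O(1)}$, and this is the source of $\log^*n$.

\section{Proofs}

In this section, a \emph{circle} is a circle or a line, a \emph{pair} consists of two distinct points, and $f\lesssim g$ means $f=O(g)$.
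Besides basic facts about heights \cite[Chapter 1]{BG}, we use the following results.
\begin{itemize}
\item (Szemer\'edi--Trotter \cite{ST,Toth,Zahl}.) Among $n$ points of $\mathbb C^d$, there are $O(n^2/k_1+nk_2)$ pairs on lines that contain between $k_1$ and $k_2$ of the points.
\item (Polynomial partitioning \cite{GK}.) For $n$ points of $\mathbb R^2$ and $G\ge1$, there is a curve of degree $O(\sqrt G)$ such that each component of its complement contains at most $n/G$ of the points. By the theorems of B\'ezout and Harnack, a real curve of degree $D$ meets $O(D^2\sqrt G)$ components.
\item (Symmetries \cite{PZ}.) An irreducible real curve of degree $D$ that is not a circle has $O(D)$ Euclidean symmetries.
\item (Absolute Siegel lemma \cite{Zhang}, \cite[Lemme 4.7]{DP}.) A subspace $V\subseteq\overline{\mathbb Q}^N$ of dimension $m$ contains a nonzero vector of height at most $h(V)/m+\frac12\log m+1$. Here $h(V)$ is the Schmidt height, with Euclidean norms at infinity.
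\end{itemize}
Two circles share at most two points. By inclusion-exclusion, for a set of $m\ge9\vartheta^{-2}$ points,
\begin{equation}\label{eq:circles}
\text{at most $2/\vartheta$ circles contain $\vartheta m$ or more of the points, and their sizes sum to at most $2m$.}
\end{equation}

\subsection{A weighted count}

Fix a large absolute constant $C_0$.
Let $\lambda(n)$ be the number of applications of $u\mapsto(\log u)^{C_0}$ needed to bring $n$ below a large constant depending on $C_0$.
Then $\lambda$ is nondecreasing and $\lambda(n)=O(\log^*n)$.

Let $K\ge1$ and $\theta=K^{-1/10000}$.
A circle is \emph{heavy} for a finite set $X$ if it contains at least $\theta|X|$ points of $X$.
A \emph{bundle} is a set of at most $K$ unordered pairs with a common bisector.
A \emph{$K$-system} on $X$ is a family of disjoint bundles of pairs from $X$, with no pair on a circle heavy for $X$.
Given $\gamma>0$, its \emph{density} is
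$$\Phi=|X|^{-2}\sum_\beta|\beta|^{1+\gamma},$$
the sum being over its bundles.

\begin{proposition}\label{prop:main}
There are $A,\gamma>0$ such that every $K$-system on $n$ points has $\Phi\le A^{1+\lambda(n)}K^{0.99\gamma}$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rich}]
Consider the lines that bisect at least $k$ pairs of $\Pi_k$.
At least half of these pairs can be arranged in bundles of size $k$, so there are at most $2A^{1+\lambda(n)}k^{-\gamma/100}n^2$ of them.
This gives Theorem \ref{thm:rich}.

If a circle contains exactly $\eps n$ points, then $|\bis|\ge\min(\eps/2,1-\eps)\eps n^2/2$ by \cite[Lemma 5]{Lund}.
So, for Theorem \ref{thm:main}, we may assume that $n$ is large and no circle contains $n/100$ points.
Choose $k=2^{O(\log^*n)}$ so that the bound above is at most $n^2/10$.
By (\ref{eq:circles}), at most $n^2/100$ pairs are outside $\Pi_k$.
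The remaining pairs determine at least $n^2/(10k)$ bisectors.
\end{proof}

The rest of the paper proves Proposition \ref{prop:main}.

\subsection{Heights}\label{sec:heights}

Identify the plane with $\mathbb C$, and let $X$ be a set of $n$ points.
Sharing a bisector and being concyclic are polynomial conditions over $\mathbb Q$.
By Tarski's transfer principle, we may assume that $X$ lies in a number field that contains $i$ and is closed under conjugation.
Write $a^1=a$ and $a^2=\bar a$ for the two \emph{coordinates} of $a$.
A \emph{curve} is given by a nonzero $f\in\overline{\mathbb Q}[z,w]$, and contains $a$ if $f(a,\bar a)=0$.
Vanishing on a subset of $X$ is a linear condition over $\overline{\mathbb Q}$, so the restriction on the coefficients is harmless.
By B\'ezout's theorem, an irreducible curve of degree $D$ with more than $D^2$ points is real.

We write $\int dv$ for the weighted sum over places, normalized so that the archimedean places have total weight $1$, the product formula reads $\int\log|\alpha|_v\,dv=0$, and the Weil height is $h(\alpha)=\int\log^+|\alpha|_v\,dv$.

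\medskip\noindent{\bf A metric on pairs.}
For a finite set $T$, put $H(T)=\int\log\max_{a,b\in T}|a-b|_v\,dv$.
This is invariant under similarities, and $H(\{0,1,\alpha\})=h(\alpha)+O(1)$.
If $T$ and $T'$ share two points, the product formula gives $H(T\cup T')\le H(T)+H(T')+1$.
Hence
$$\rho(x,y)=1+H(x\cup y)\qquad(x\ne y)$$
is a metric on pairs.
For $s\ge1$, let the \emph{ball} $B(x,s)\subseteq X$ be the union of the pairs within distance $s$ of $x$, and let $N(x,s)=|B(x,s)|$.
Any two points of $B(x,s)$ form a pair within distance $2s$ of $x$.
If $x=\{0,1\}$, all points of $B(x,s)$ have height $O(s)$.

\begin{lemma}\label{lem:cover}
\textup{(a)} From any family of balls one can select balls that pairwise share at most one point, so that every ball of the family lies in $B(x,5s)$ for some selected $B(x,s)$.

\textup{(b)} Given $a\in X$ and $s\ge1$, any subset of $X\setminus\{a\}$ can be partitioned into \emph{clusters} so that $\rho(ab,ab')\le8s$ for $b,b'$ in the same cluster, and
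$$\sum_{\textup{clusters}}\ \max_{b\textup{ in the cluster}}N(ab,s)\le2n.$$
\end{lemma}
\begin{proof}
For (a), go through the balls by decreasing radius, and select one unless its center is within $4s$ of the center of an earlier selected ball of radius $s$.
For (b), do the same with the balls $B(ab,s)$, ordered by decreasing size, and assign each $b$ to itself or to the earlier point that blocked it.
The selected balls meet only in $a$.
\end{proof}

We refer to these as the clusters \emph{at $a$}, at scale $s$.
At most $2n/N$ of them contain a point $b$ with $N(ab,s)\ge N$.

\medskip\noindent{\bf Curves of small height.}
By the absolute Siegel lemma, any $(D+1)(D+2)/4$ or fewer points of height $O(s)$ lie on a curve of degree at most $D$ whose coefficient vector has height $O(Ds)$.

\begin{lemma}\label{lem:curve}
An irreducible curve $\Gamma$ of degree $D$ has a set of at most $2D^2$ \emph{special} points with the following property.
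Suppose that $a$ is not special, and that $\Gamma$ is not a line through $a$.
If $B(ab,s)$ and $B(ab',s)$ each contain more than $4D^2$ points of $\Gamma$, then $\rho(ab,ab')\lesssim s$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is real, so its equation $F$ has the same degree $e\ge D/2$ in $z$ and in $w$.
Call $a$ special if $F=F_z=0$ at $a$, or if the coefficient of $z^e$ vanishes at $w=\bar a$.
Translate so that $a=0$, and write $F=\sum F_{jk}z^jw^k$.
Then $F_{e0}\ne0$, and $F_{j0}\ne0$ for some $j\le1$.

After dividing by $b$, there is a polynomial of degree at most $4D$ and height $O(Ds)$ through $4D^2+1$ points of $\Gamma$.
It is divisible by $F(bz,\bar bw)$, which therefore has height $O(Ds)$ by Gelfond's inequality.
The same holds for $b'$.
If $e\ge2$, comparing the coefficients of $z^e$ and $z^j$ gives $(e-j)h(b/b')\lesssim Ds$, so $h(b/b')\lesssim s$.
If $e=1$, compare $F_{10}$ with $F_{00}$ or $F_{11}$. These both vanish only for a line through $a$.
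\end{proof}

\medskip\noindent{\bf Many sets of small height.}
The next lemma uses the doubling argument behind the logarithmic rank bounds for Sylvester--Gallai type configurations and two-query codes; see \cite{DS}.

\begin{lemma}\label{lem:SG}
Let $N$ be large. Suppose that there are at least $n^2N^{-2.01}$ subsets of $X$ of size $N$, pairwise sharing at most one point, each in a ball of radius $s$.
Then a ball of radius $O(s\log^2n)$ contains at least $nN^{-1/2}$ points of their union.
\end{lemma}
\begin{proof}
We may assume that $N<n^{2/3}$ and that there are exactly $\lceil n^2N^{-2.01}\rceil$ sets.
Repeatedly delete points that lie in fewer than $d=nN^{-1.01}/4$ sets, and sets with fewer than $N/4$ points.
This removes at most half of the incidences.

Let $T$ be a set of at most $d/2$ remaining points.
At least $|T|d/2$ of the sets meet $T$ exactly once.
By averaging, some $a\notin T$ lies in so many of these that their union $T'$ has at least $|T|N^{0.98}$ points.
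Each point of $T'$ is $(1-\alpha)a+\alpha b$ with $b\in T$ and $h(\alpha)\lesssim s$.
Start from one point and repeat, trimming to $\lfloor d/2\rfloor$ points before the last step.
We obtain points $a_1,\dots,a_m$, with $m\lesssim\log n$, and a set $T$ of at least $nN^{-0.04}$ points, each written as $c=\sum_j\xi_j(c)a_j$ with a vector $\xi(c)$ of height $O(ms)$.

There are at least $|T|d$ incidences between $T$ and the sets, and most involve sets with at least $N^{0.9}$ points of $T$.
Such sets therefore cover at least $n^2N^{-0.16}$ pairs of $T$.
Let $V$ be spanned by the vectors $\xi(c)-(1-\alpha)\xi(a)-\alpha\xi(b)$, where $a,b,c\in T$ lie in a common set and $c=(1-\alpha)a+\alpha b$.
The map $\xi\mapsto\sum\xi_ja_j$ vanishes on $V$, so the $\xi(c)$ are distinct modulo $V$.
Modulo $V$, each of our sets becomes collinear.
By the Szemer\'edi--Trotter theorem, some line contains $\Omega(nN^{-0.16})$ of these points.

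Let $a,b,c$ be three points on this line.
By Cramer's rule, some linear form $\ell$ of height $O(m^2s)$ vanishes on $V$ but not on $\xi(b)-\xi(a)$.
Then $(c-a)/(b-a)=\ell(\xi(c)-\xi(a))/\ell(\xi(b)-\xi(a))$ has height $O(m^2s)$.
\end{proof}

\medskip\noindent{\bf Cells.}
At a finite place, put $\delta_v^i(a,b)=\log|a^i-b^i|_v$.
At an archimedean place we follow \cite[Section 3]{OAI}.
For each coordinate, take nested square grids with sides in ratio $2$, and with uniformly random direction, logarithmic phase, and shifts.
Let $\delta_v^i(a,b)$ be the logarithm of the side of the smallest square that contains $a^i$ and $b^i$, minus a constant.
The law of the grids is invariant under similarities, and a set of diameter $1$ is cut by the grid of side $e^u$ with probability $O(e^{-u})$.
So the error $\delta_v^i(a,b)-\log|a^i-b^i|_v$ is bounded below, has an exponential tail, and has a law that does not depend on the pair.
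We choose the constant so that its mean is zero.

From now on a \emph{place} $v$ includes the choice of grids, and also a number $\tau$ uniform in $[0.6,0.8]$, and $\int dv$ averages over these.
Each $\delta_v^i$ satisfies the ultrametric inequality, and
\begin{equation}\label{eq:product}
\int\delta_v^i(a,b)\,dv=0\qquad(a\ne b).
\end{equation}
A \emph{cell} of radius $r\in\mathbb R$, in coordinate $i$ at $v$, is a class of the equivalence relation $\delta_v^i\le r$ on $X$.
We measure families of cells by $dC=dv\,dr$, summed over coordinates and classes.
By (\ref{eq:product}),
\begin{equation}\label{eq:three}
\text{the cells that contain two given points $b,b'$ but not $a$ have measure }O(\rho(ab,ab')).
\end{equation}

A \emph{trapezoid} consists of two different pairs $x=(a,b)$ and $y=(c,d)$ with a common bisector.
The reflection $\sigma(z)=u\bar z+u'$ in the bisector exchanges $a$ with $b$, and $c$ with $d$.
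For distinct $e,e'\in x\cup y$,
\begin{equation}\label{eq:reflect}
\delta_v^1(\sigma e,\sigma e')=\delta_v^2(e,e')+\log|u|_v+O(\zeta_v),
\end{equation}
where $\zeta_v$ is the sum of the absolute grid errors among the four points.
It vanishes at finite places, and $\int\zeta_v^2\,dv\lesssim1$.

\subsection{An extremal system}

Suppose that Proposition \ref{prop:main} is false.
For each large integer $A$, put $\gamma=1/A$, and choose $K$ and a $K$-system that violates it.
Replace this system by one that maximizes $\Phi/A^{\lambda(|X|)}$ among all $K$-systems on subsets $X$ of its points, and let $n=|X|$.
Asymptotic notation refers to $A\to\infty$, and we pass to subsequences freely.
\emph{Almost all} means all except a set of measure $o(1)$.

Since $\Phi\le K^\gamma$, we have $K^\gamma\ge A^{100}$. Put
$$\Delta=K^{2\gamma}=K^{o(1)},\qquad M=(\log n)^{C_0},\qquad M_1=\max(M,K^{0.8}).$$
Let $\mu_0$ be the uniform measure on $X$.
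Let $\nu_0$ be the probability measure on ordered pairs that gives each pair of a bundle $\beta$ weight proportional to $|\beta|^\gamma$.
Each pair has weight at most $K^\gamma/n^2$.
Almost all pairs lie in bundles of size at least $K^{0.9}$, so $n\ge K^{0.9}$.

Let $T\subseteq X$. From each bundle $\beta$, choose a proportion $\alpha_\beta$ of its pairs, all inside $T$ and none on a circle heavy for $T$.
By extremality,
\begin{equation}\label{eq:extremal}
\sum_\beta\nu_0(\beta)\alpha_\beta^{1+\gamma}\le
\begin{cases}\mu_0(T)^2&\text{always,}\\ \mu_0(T)^2/A&\text{if }|T|\le M.\end{cases}
\end{equation}
If $|T|\ge\theta n$, then by (\ref{eq:circles}) only $O(\theta n^2)$ pairs of the system lie on circles heavy for $T$.
So Jensen's inequality gives the first of the bounds
\begin{equation}\label{eq:upper}
\nu_0(T\times T)\le\mu_0(T)^{2-2\gamma}+O(\Delta\theta),\qquad
\nu_0(T\times T')\lesssim\big(\mu_0(T)\mu_0(T')\big)^{1-\sqrt\gamma}.
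\end{equation}
The second is trivial if $\mu_0(T)\mu_0(T')\le\Delta^{-1/\sqrt\gamma}$.
Otherwise, with $|T|\le|T'|$, apply the first to the union of $T$ and a random $|T|$-element subset of $T'$.

\medskip\noindent{\bf Balls on curves.}
Call $U\subseteq X$ \emph{$G$-generic} if every curve of degree at most $G$ contains at most $n/G$ points of $U$.
By removing curves greedily, we can make $X$ into a $G$-generic set by deleting a curve of degree at most $G^2$.

\begin{lemma}\label{lem:flat}
Let $U$ be $G$-generic, with $G$ large, and let $D,R\ge1$.
There are $O(R^2D^2n^2/\sqrt G)$ pairs $x$ such that, for some $s$, an irreducible curve of degree at most $D$ contains at least $\max(D^2G,N(x,5s)/R)$ points of $U\cap B(x,s)$.
\end{lemma}
\begin{proof}
Select balls by Lemma \ref{lem:cover}(a), and let $T_1,T_2,\dots$ be the corresponding sets of points on curves.
There are at most $R^2\sum|T_j|^2$ pairs to count.
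Take a polynomial partition of $U$, and treat the partitioning curve as one more class.
Every class has at most $n/G$ points.
Each $T_j$ meets $O(D^2\sqrt G)$ classes, so it has $\Omega(|T_j|^2/(D^2\sqrt G))$ pairs within classes.
No pair lies in two of the $T_j$, and there are at most $n^2/G$ pairs within classes.
\end{proof}

\medskip\noindent{\bf Growth.}
The next lemma is the only place where we use the factor $A^{\lambda(n)}$.

\begin{lemma}\label{lem:good}
There is a $K^{1/100}$-generic set $U_0$ such that almost all pairs $x$ are \emph{good}, in the following sense. There is a number $r(x)\ge1$, and, with $\beta$ the bundle of $x$:
\begin{enumerate}
\item[\textup{(i)}] $|\beta|\ge K^{0.9}$, $x$ meets $U_0$, and $x$ lies on no circle with $\theta^2n$ or more points;
\item[\textup{(ii)}] fewer than $|\beta|/A$ other good pairs $y\in\beta$ have $\rho(x,y)<r(x)$;
\item[\textup{(iii)}] $N(x,r(x))\ge K^{0.8}$, and $N(x,25N^{17/\log A}r(x))\ge N$ for $1\le N\le M_1$.
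\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_0$ be the complement of a curve $Z$ of degree $D\le K^{1/50}$.
We count pairs with both points on $Z$.
The components that are not real curves contain $O(D^2)$ points.
Pairs on a single circular component number $O(\theta n^2)$.
Apart from symmetries of these circles, $O(D^3)$ reflections map a real component to a real component, and each accounts for at most $n$ pairs.
By B\'ezout's theorem, each bundle has at most $D^2$ further pairs on $Z$.
So almost all pairs meet $U_0$. The rest of (i) follows from (\ref{eq:circles}).

Let $r(x)$ be the least $s\ge1$ such that at least $|\beta|/A$ pairs of $\beta$ meet $U_0$ and lie within distance $s$ of $x$.
This exists for almost all $x$, and gives (ii) and the first part of (iii).
For the second part, it is enough to show that almost no $x$ has a radius $s\ge r(x)$ with
$$N(x,25s)\le\min\big(M,A^{1/5}N(x,s)\big).$$
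Fix such an $s$ for each such $x$.
By Lemma \ref{lem:flat}, we may ignore those $x$ for which a circle contains $\theta^2N(x,5s)$ points of $U_0\cap B(x,5s)$.
Apply Lemma \ref{lem:cover}(a) to the others.
The enlarged balls $T=B(x,5s)$ satisfy $|T|\le M$ and $\sum\mu_0(T)^2\le2A^{2/5}$.
By (\ref{eq:circles}), at most $2\theta^2|T|^2$ pairs of $T$ meet $U_0$ and lie on a circle heavy for $T$.
Let $\alpha_\beta$ be the proportion of pairs of $\beta$ that lie in $T$ and meet $U_0$.
Then (\ref{eq:extremal}) gives $\sum\nu_0(\beta)\alpha_\beta^{1+\gamma}\lesssim\mu_0(T)^2/A$.
Each of our pairs lies in some $T$ for which its bundle has $\alpha_\beta\ge1/A$, and $A^\gamma\le2$.
So their total measure is $O(A^{-3/5})$.
\end{proof}

\medskip\noindent{\bf Regular measures.}
We will need to run the same argument for $\nu_0$ and for a part of it.
Let $\mu$ be uniform on a set $S\subseteq X$ with $|S|\ge n/\log A$.
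Let $\nu$ be the normalized restriction of $\nu_0$ to a symmetric set of good pairs in $S$, of $\nu_0$-measure $\Omega(\mu_0(S)^2)$.
We call $(\mu,\nu)$ \emph{regular} if the support of $\nu$ contains a proportion at least $A^{-1/2}$ of each bundle that it meets, and, uniformly for $T\subseteq S$,
\begin{equation}\label{eq:regular}
\nu(T\times T)\le\mu(T)^2+o(1).
\end{equation}
A regular $\nu$ gives each pair weight at most $\Delta/n^2$, and (\ref{eq:upper}) gives
\begin{equation}\label{eq:rect}
\nu(T\times T')\lesssim\big(\mu(T)\mu(T')\big)^{1-o(1)}.
\end{equation}
Applying (\ref{eq:regular}) to the complement of $T$ gives $\nu(T\times S)\ge\mu(T)-\mu(T)^2/2-o(1)$.
Splitting sets into small parts shows that the marginal of $\nu$ is within $o(1)$ of $\mu$ in total variation.

Removing the bundles that are met in a proportion less than $A^{-1/2}$ costs $\nu_0$-measure at most $A^{-1/2}$.
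So we may delete a set of measure $o(1)$ from a regular measure and keep it regular, and $(\mu_0,\nu_0)$ becomes regular after such a deletion.
A \emph{random trapezoid} is obtained by choosing $x$ according to $\nu$, and then another pair $y$ of its bundle according to $\nu$.

\subsection{Sieving with cells}\label{sec:sieve}

In this subsection and the next two, $(\mu,\nu)$ is regular, $\eps_0$ is a small constant, and $g\ge1$ satisfies $\nu\{x:r(x)>g\}\le\eps_0$.
Implied constants, and the required smallness of $\eps_0$, may depend on the constant in the definition of regularity.

For $t\ge g$, take the graph of pairs with $r(x)\le t$, and repeatedly delete any point $a$ whose remaining pairs $(a,b)$ have measure less than $\mu(a)/100$.
Let $X_t$ and $E_t$ be the remaining points and ordered pairs.
These increase with $t$, and (\ref{eq:regular}) gives $\mu(X_g)\ge1-\eps_0$.
Write $\mu_t(T)=\mu(T\cap X_t)$.
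For $T\subseteq X_t$, write $\vol T=\nu(E_t\cap(T\times X_t))\ge\mu(T)/100$. Then
\begin{equation}\label{eq:cheeger}
\nu\big(E_t\cap(T\times(X_t\setminus T))\big)\gtrsim\vol T\qquad\text{if }\mu(T)\le0.8.
\end{equation}
This follows from (\ref{eq:rect}) when $\mu(T)$ is below a small constant, and from (\ref{eq:regular}) otherwise.

\begin{lemma}\label{lem:sieve}
Let $E$ be a set of ordered pairs, and $s\ge1$.
For each cell $C$ of some family, suppose given a number $N$ and a set $Z$ disjoint from $C$, such that
$$e(C):=\nu\{(a,b)\in E:\ a\in Z,\ b\in C,\ N(ab,s)\ge N\}\ge\frac{\Delta^2|Z|}{nN}.$$
Then $\int e(C)^2/\nu(E\cap(Z\times X))\,dC\lesssim s\,\nu(E)$.
\end{lemma}
\begin{proof}
Form clusters at scale $s$ from the neighbors of each $a$.
Choose $(a,b)\in E$ with weight $\nu(a,b)$, and resample $b'$ from the cluster of $b$ according to $\nu$.
The pairs counted by $e(C)$ lie in at most $2n|Z|/N$ clusters.
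Clusters whose part in $C$ has weight less than $2\Delta/n^2$ account for at most half of $e(C)$.
In any other cluster, two samples from $C$ differ with probability at least $1/2$.
By Cauchy--Schwarz, the triples with $a\in Z$ and with $b\ne b'$ in $C$ have weight at least $e(C)^2/(8\nu(E\cap(Z\times X)))$.
Now integrate, using (\ref{eq:three}).
\end{proof}

Apply this to $E_t$, with $Z=X_t\setminus C$, using (\ref{eq:cheeger}) and Lemma \ref{lem:good}(iii).
Taking $N=K^{0.8}$ gives
\begin{equation}\label{eq:S1}
\int_{\mu(C)>0.6}\vol(X_t\setminus C)\,dC\lesssim t.
\end{equation}
Taking $N=\max(K^{0.8},p^{-2})$ shows that, for $p\ge M_1^{-1/2}$,
\begin{equation}\label{eq:S2}
\text{the cells with $\mu(C)\le0.8$ and $\mu_t(C)\ge p$ have measure }O(tp^{-2-o(1)}).
\end{equation}

\medskip\noindent{\bf The diameter.}
Let $W$ be the least $s\ge g$ such that a ball $B(x_0,s)$ contains $X_g$, and fix such an $x_0$.

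\begin{lemma}\label{lem:diam}
\textup{(a)} Let $s\ge g$ and $N\ge K^{0.8}$, and suppose that $N(x,s)\ge N$ for all $x\in E_g$.
If a ball of radius $s$ contains $nN^{-1/2}$ points of $X_g$, then $W\le\Delta^{O(1)}s$.

\textup{(b)} $W\le g\Delta^{O(1)}(\log n)^{C_1}$, where $C_1$ is absolute and independent of $C_0$.
\end{lemma}
\begin{proof}
(a) Form the clusters of $E_g$ at scale $s$.
Given $T\subseteq X_g$, let $T^+$ consist of $T$ and all $a$ that have two points of $T$ in one cluster.
If $T$ lies in a ball of radius $s'\ge s$, then $T^+$ lies in the concentric ball of radius $10s'$.
A point outside $T^+$ has at most $2n/N$ neighbors in $T$.

If $|T|\ge nN^{-1/2}$, then at least half of $\vol T$ comes from pairs ending in $T^+$, so $|T^+|\gtrsim n/\Delta$.
From then on, (\ref{eq:cheeger}) gives $\vol(T^+\setminus T)\gtrsim\min(\vol T,\vol(X_g\setminus T))$.
After $O(\log\Delta)$ steps, fewer than $n/\Delta^2$ points remain.
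Every point has $\Omega(n/\Delta)$ neighbors, so one more step covers $X_g$.

(b) Every $x\in E_g$ has $N(x,g\log n)\ge M_1$.
Since sizes are at most $n$, one of the first $O(\log\log n)$ radii $s=40^jg\log n$ satisfies $N(x,40s)\le N(x,s)^{1.001}$.
By pigeonholing and deleting points of low degree, we find $s$, $N\ge M_1/2$, and a graph $E'\subseteq E_g$ as follows.
Its pairs satisfy this inequality and $N\le N(x,s)<2N$.
It has at least $\kappa n^2$ edges and minimum degree at least $\kappa n$, where $\kappa=1/(\Delta\log^3n)$.
For $C_0$ large, $\kappa\ge M_1^{-0.0001}$.

Most edges of $E'$ lie in clusters of size at least $N'=\lfloor\kappa N/8\rfloor$.
Apply Lemma \ref{lem:cover}(a) to the balls of radius $8s$ around these edges.
Each enlarged ball contains $O(N^{2.002})$ pairs.
So we obtain at least $n^2N'^{-2.01}$ sets of $N'$ vertices of $E'$, as in Lemma \ref{lem:SG}.
Thus a ball of radius $O(s\log^2n)$ contains a set $T$ of $nN^{-1/2}$ vertices of $E'$.
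Forming $T^+$ with the clusters of $E'$ gives $|T^+|\ge\kappa n/2\ge nM_1^{-1/2}$.
Now apply (a) with $M_1$ in place of $N$.
\end{proof}

Put $L=\Delta W/g$. We choose $C_0>2\cdot10^6C_1$, so that
$$L^{10^6}\le M_1.$$

\begin{lemma}\label{lem:outlier}
There is a ball $X^*=B(x_0,O(W))$ such that almost every pair that meets $X_g$ lies in $X^*$ and has $r(x)\lesssim W$.
\end{lemma}
\begin{proof}
Normalize so that $x_0=\{0,1\}$.
Suppose that two reflections $\sigma_1\ne\sigma_2$ both map a pair $(b,d)$ into $X_g$.
Then $\sigma_2\sigma_1$ is a rotation or translation with coefficients of height $O(W)$.
As in \cite[Lemma 3.2]{LSZ}, the points $b,\sigma_1b,\sigma_2b$ lie on a circle about its center, or on a line in its direction.
The equation of this circle has height $O(W)$.
A point on two such circles has height $O(W)$.
So, if $X^*$ is large enough, each $b\notin X^*$ lies on at most one of them, say $\Gamma_b$.

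The pairs $(a,b)$ with $a\in\Gamma_b$ have measure $O(\Delta\theta)$.
Suppose that the other pairs with $a\in X_g$ and $b\notin X^*$ have measure bounded below.
Then they form $\Omega(n^2K^{0.8}/\Delta)$ trapezoids $(a,b),(c,d)$.
But $(b,d)$ determines such a trapezoid, a contradiction.
Finally, almost every pair in $X^*$ shares $X^*$ with more than $|\beta|/A$ other good pairs of its bundle, so $r(x)\lesssim W$ by Lemma \ref{lem:good}(ii).
\end{proof}

\subsection{Greatest common divisors}

At a place $v$, call a cell \emph{central} if $\mu(C)>\tau$.
Let $R_v^i$ be the least radius of a central cell in coordinate $i$.
Let $\pi_v^i(a)$ be the length of the set of radii at which the central cell exists and omits $a$.
We call this the \emph{pole} of $a$, and put $\pi_v=\max_i\pi_v^i$ and $\pi=\int\pi_v\,dv$.
For a pair $x$, put
$$e_v(x)=\max_i\big(\delta_v^i(x)-R_v^i\big),\qquad\gc_v(x)=\max(0,-e_v(x)),\qquad\gc(x)=\int\gc_v(x)\,dv.$$
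A \emph{box} of depth $r>0$ is an intersection of two cells, its \emph{sides}, with radii $R_v^1-r$ and $R_v^2-r$ in the two coordinates.
Thus $\gc(x)$ is the measure of the boxes that contain $x$.

By (\ref{eq:reflect}), for a trapezoid the left side of the following inequality is independent of $i$ up to $O(\zeta_v)$. Hence
\begin{equation}\label{eq:diamlocal}
\max_{e,e'\in x\cup y}\delta_v^i(e,e')-\delta_v^i(x)\le\gc_v(x)+\max_{e\in x\cup y}\pi_v(e)+O(\zeta_v).
\end{equation}
Integrating,
\begin{equation}\label{eq:rho}
\rho(x,y)\lesssim1+\gc(x)+\pi(a)+\pi(b)+\pi(c)+\pi(d).
\end{equation}
A cell $C$ is a side of at most $\mu_t(C)/p$ boxes of $\mu_t$-measure at least $p$.
Summing (\ref{eq:S2}) over dyadic values of $\mu_t(C)$ shows that, for $p\ge M_1^{-1/2}$,
\begin{equation}\label{eq:S3}
\text{the boxes of $\mu_t$-measure at least $p$ have measure }O(tp^{-2-o(1)}).
\end{equation}
Our goal is to improve the exponent $2$.
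This requires sets that do not lie on curves of low degree.

\medskip\noindent{\bf Generic blocks.}
Suppose that we have a curve $Z$ of degree at most $D$, clusters at $a$ at scale $s$, and $N\ge D^{100}$ large.
Call $b\in Z$ \emph{rich} if its cluster has at least $N^{1/4}$ points on a component through $b$.
Each cluster has at most $DN^{1/4}$ other points of $Z$.
By Lemma \ref{lem:curve}, there is a constant $C_2$ such that, for each component, one of the following holds:
\begin{equation}\label{eq:alt}
\begin{gathered}
\text{$a$ is special for it;}\qquad\text{it is a line through $a$;}\\
\text{all its rich points lie in $B(ab,C_2s)$, for any one of them $b$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:U}
There is an $L^{3000}$-generic set $U$ such that almost every pair that meets $X_g$ also meets $U$.
\end{lemma}
\begin{proof}
If $L^{3000}\le K^{1/100}$, take $U_0$.
Otherwise $\Delta=L^{o(1)}$.
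Let $U$ be the complement of a curve $Z$ of degree at most $D=L^{6000}$.
Put $N=D^{100}$ and $s=L^{1/2}g$, so that $N(x,s)\ge N$ on $E_g$.
It suffices to show that almost no $(a,b)\in E_g$ has $b\in Z$.

The pairs with $b$ not rich have measure $O(\Delta DN^{-3/4})$.
The first case of (\ref{eq:alt}) contributes $O(\Delta D^2/n)$.
The second contributes $O(\Delta(N^{-1/4}+\theta))$, by the Szemer\'edi--Trotter theorem.
By Lemma \ref{lem:diam}(a), a ball of radius $C_2s$ has fewer than $nN^{-1/2}$ points of $X_g$, so the third contributes $O(\Delta DN^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $t\ge g$, $L^{-100}\le p\le1/2$, and $Q=\Delta/p$.
Apart from measure $O(1/Q)$, the restriction of $\nu$ to $\{(a,b)\in E_t:b\in U\}$ is a mixture of probability measures, called \emph{blocks}, with the following properties.
Each block is supported in a ball of radius $O(p^{-o(1)}t)$, and gives each value of $b$ probability at most $Q^{-10}$.
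If we choose for each block a curve of degree at most $Q$, then the total weight of the event that $b$ lies on the chosen curve is $O(1/Q)$.
\end{lemma}
\begin{proof}
Let $N=Q^{100}\le\max(K^{0.8},p^{-200})$.
Take $s\lesssim p^{-o(1)}t$ with $N(x,s)\ge N$ on $E_t$.
At each $a$, form clusters at scale $s$.
Apply Lemma \ref{lem:cover}(b) again, to one point from each cluster at scale $(5C_2+8)s$.
This merges the clusters into \emph{groups} with $\sum_{\text{groups}}\max_bN(ab,5C_2s)\le2n$.
Discard the groups of weight less than $Q^{10}\Delta/n^2$. Their total weight is $O(\Delta Q^{10}/N)$.

For the remaining pairs, also form clusters at scale $s$ at the second endpoints.
Given $(a,b)$, resample $b'$ from the group of $b$ according to $\nu$, and record $b'$ together with the cluster at $b'$ that contains $a$.
The blocks are the conditional laws of $(a,b)$ given this record.
In a block, $a$ ranges over a cluster, and, given $a$, the point $b$ ranges over a whole group.
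Outside blocks of total weight $O(\Delta Q^{10}/N)$, each value of $a$ also has probability at most $Q^{-10}$.

Now choose the curves.
Points $b$ that are not rich contribute $O(\Delta QN^{-3/4})$.
Special points $a$ contribute $O(Q^{-8})$.
In the second case of (\ref{eq:alt}), the line $\ell$ through $a,b$ has between $N^{1/4}$ and $nL^{-3000}$ points of $U$.
By Cauchy--Schwarz and the Szemer\'edi--Trotter theorem, the sum of $|\ell\cap X||\ell\cap U|$ over such lines is $O(n^2Q^{-10})$.

In the third case, consider the rich points of one component in one group.
If there are at most $Q^{-3}\max_bN(ab,5C_2s)$ of them, the total contribution is $O(\Delta Q^{-2})$.
Otherwise, each of these pairs is counted by Lemma \ref{lem:flat} with $D=Q$, $R=Q^3$, and $G=Q^{20}$.
The contribution is again $O(\Delta Q^{-2})$.
\end{proof}

\medskip\noindent{\bf The auxiliary polynomial.}

\begin{lemma}\label{lem:aux}
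Let $\alpha,\alpha'$ be measures on $B(x,s)$, with $\alpha$ of mass at most $1$ and $\alpha'$ of mass $1$.
Suppose that $\alpha(Z)\le1/D$ for every curve $Z$ of degree at most $2D$.
If $c_1,\dots,c_{D^2}$ are independent samples from $\alpha'$, then
$$\sum_b\alpha(b)\ \EE\int\max_{c_l\ne b}\min_i\big(\delta_v^i(x)-\delta_v^i(b,c_l)\big)^+dv\lesssim Ds.$$
\end{lemma}
\begin{proof}
Normalize so that $x=\{0,1\}$.
Since the grid errors are bounded below, it suffices to bound $\int\log(1/\epsilon_v)\,dv$, where $\epsilon_v=\min(1,\min_{c_l\ne b}\max_i|b^i-c_l^i|_v)$.
This is always $O(D^2s)$.
Take $f$ of degree at most $2D$ and height $O(Ds)$ that vanishes at the $c_l$.
The points $b$ with $f(b)=0$ contribute $O(Ds)$.
For the others, expanding $f(b)-f(c_l)$ gives
$$|f(b)|_v\le\epsilon_v\|f\|_v\max(1,|b|_v,|\bar b|_v)^{2D},$$
with an extra factor $e^{O(D)}$ at archimedean places.
The product formula for $f(b)$ finishes the proof.
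\end{proof}

\begin{proposition}\label{prop:gcd}
Let $t\ge g$ and $0<\eta\le1/2$.
Let $\gc^\eta(x)$ be the measure of the boxes that contain $x$ and have $\mu_t$-measure less than $\eta$.
Consider the pairs of $E_t$ that lie in $X^*$ and meet $U$.
After deleting a set of measure $O(\eta/\Delta)$, they satisfy
$$\sum_x\nu(x)\gc^\eta(x)\lesssim(\eta^{0.04}+L^{-1})\,t.$$
\end{proposition}
\begin{proof}
First consider the boxes of $\mu_t$-measure $O(L^{-100})$.
A random pair from $X_g$ has $\delta_v^i\ge R_v^i$ with probability bounded below, and the same holds for $\delta_v^i\le R_v^i$. Hence
\begin{equation}\label{eq:frame}
\int|R_v^i-\delta_v^i(x_0)|\,dv\lesssim W.
\end{equation}
Apply Lemma \ref{lem:aux} with $D=\lceil L^{50}\rceil$, with $\alpha$ the restriction of $\mu_0$ to $U\cap X^*$, and with $\alpha'$ uniform on $X_t\cap X^*$.
By (\ref{eq:frame}), we may replace $\delta_v^i(x_0)$ by $R_v^i$.
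Such a box $P$ containing $b$ contains another sample point with probability $\Omega(D^2\alpha'(P\setminus\{b\}))$.
So these boxes contribute $O(\Delta W/D)=O(t/L)$.

Next fix a dyadic $p$ with $L^{-100}\le p\le\eta$, and consider the boxes with $p\le\mu_t(P)<2p$.
Put $D=\lceil p^{-1/4}\rceil$, and take the blocks of Lemma \ref{lem:blocks}.
In each block, greedily remove curves of degree at most $2D$ that contain $b$ with probability more than $1/D$.
These form a curve of degree at most $2D^2\le Q$, so the total weight lost is $O(p/\Delta)$.
Let $U'$ be the set of $b\in U\cap X_t$ that keep at least half of their weight.
Delete the pairs of $E_t$ that meet $U\setminus U'$. They have measure $O(p/\Delta)$.

By (\ref{eq:rect}) and (\ref{eq:S3}), the boxes with $\mu(P\cap U')<p^{1.1}$ contribute $O(tp^{0.09})$.
Let $m$ be the measure of the remaining boxes, and let $P$ be one of them.
The surviving weight with $b\in P$ is at least $p^{1.1}/200$.
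At least half of it lies in blocks that give $P$ probability $\Omega(p^{1.1})$.
There, $D^2$ samples of the second endpoint hit $P\setminus\{b\}$ with probability $\Omega(D^2p^{1.1})$.

We set aside the pairs $(a,b)$ with $b\in P$ and $a$ in a side of $P$.
By (\ref{eq:rect}) and (\ref{eq:S2}), their weight integrates over $P$ to $O(tp^{-o(1)})$.
At a place $v$, the boxes that contain $b$ and another sample $c_l$, and have $a$ in neither side, have total depth at most $\max_l\min_i(\delta_v^i(a,b)-\delta_v^i(b,c_l))^+$.
Here $\delta_v^i(a,b)$ can be replaced by its value at the center of the block, at an integrated cost $O(tp^{-o(1)})$.
Applying Lemma \ref{lem:aux} in each block, we find
$$mp^{1.1}\lesssim tp^{-o(1)}+\frac{Dtp^{-o(1)}}{D^2p^{1.1}}.$$
Thus $m\lesssim tp^{-1.95-o(1)}$, and by (\ref{eq:rect}) these boxes contribute $O(tp^{0.04})$.
Sum over $p$.
\end{proof}

\subsection{Poles}

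We now show that a pole of one point of a bundle is usually shared by others.
For a trapezoid, let $\sh_v$ be the sum of the quantities $\min(\pi_v^i(e),\pi_v^i(e'))$, over both $i$ and distinct $e,e'\in x\cup y$, and the quantities $\min(\pi_v^i(a),\pi_v^{3-i}(b))$.

\begin{lemma}\label{lem:poles}
For all fixed $\kappa,\eps>0$ there is $\eta>0$ such that the following holds for large $A$.
Let $t\ge1$, $Y\subseteq S$, $\xi=\mu(Y)$, and $E\subseteq S\times Y$, with $\kappa\xi\le\nu(E)\le\xi$.
Suppose that $\pi(b)\le t/\kappa$ for $(a,b)\in E$.
Suppose also that $E$ contains a proportion at least $A^{-2/3}$ of each bundle it meets, and that these pairs are within distance $t/\kappa$ of each other.
Then, for a random trapezoid $x=(a,b)$, $y=(c,d)$ from $E$,
$$\pi_v(b)\le f_v+m_v+O\big(\sh_v+\zeta_v+(\eta\xi)^{-1}\EE_y\sh_v\big),$$
where $f_v\ge0$ and $\EE\int f_v\,dv\le\eps t$.
Here $m_v$ is the measure of the cells at $v$, of radius less than $R_v^i$, in which the first endpoints of $E$ have $\mu$-measure more than $\eta\xi^3$.
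\end{lemma}
\begin{proof}
Say that a cell is \emph{attached} to $b$ if it contains $b$, belongs to coordinate $i$, and has radius $R_v^i-r$ with $0<r<\pi_v^{3-i}(b)$.
These cells have measure at most $2t/\kappa$.

Suppose that $P=\pi_v(b)=\pi_v^2(b)$; the other case is symmetric.
Let $P'$ be the largest of $\pi_v(a)$, $\pi_v^2(c)$, $\pi_v^2(d)$, and $\min(\pi_v^1(c),\pi_v^1(d))$.
Then $\min(P,P')\le\sh_v$.
If $P>P'$, then $\delta_v^2(b,c)=\delta_v^2(b,d)=R_v^2+P$, while $\delta_v^2(a,c)$ and $\delta_v^2(a,d)$ are at most $R_v^2+P'$.
One of $\delta_v^1(a,c),\delta_v^1(a,d)$ is at most $R_v^1+P'$.
So (\ref{eq:reflect}) gives
$$\delta_v^1(b,c),\ \delta_v^1(b,d)\le R_v^1-P+2P'+O(\zeta_v).$$
In either case, the cells at $v$ that are attached to $b$ and contain $y$ have measure at least $\pi_v(b)-O(\sh_v+\zeta_v)$.

Let $f_v$ be the measure of those among them that are not counted by $m_v$, and for which at most a proportion $\eta\xi$ of the choices of $y$ have $\pi_v^{3-i}(d)\ge\pi_v^{3-i}(b)$.
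If the last condition fails, then $\pi_v^{3-i}(b)\le(\eta\xi)^{-1}\EE_y\sh_v$.
This proves the stated inequality.
It remains to show that the triples $(x,y,C)$ counted by $f_v$ have total weight at most $\eps\kappa\xi t$, where $x$ has weight $\nu(x)$.

\emph{Pruning.}
Let $s$ be a large constant multiple of $t/\kappa$, and let $\eps'$ be small in terms of $\eps,\kappa$.
View $E$ as a bipartite graph.
For $N=1,2,4,\dots$ in turn, remove the edges with $N(y,s)<N$.
Then repeatedly remove first endpoints $a$ of weighted degree less than $\eps'\xi\mu(a)$, and second endpoints $b$ of weighted degree less than $\eps'\mu(b)$.
Call the result $E(N)$.
The edges removed along with vertices have total weight at most $2\eps'\xi$, so we may ignore them as values of $y$.
Every other $y$ with $N\le N(y,s)<2N$ lies in $E(N)$.
Let $C_N^1,C_N^2$ be the sets of first and second endpoints of $E(N)$ in $C$, and put
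$$p_N(C)=\max\big(\mu(C_N^1),\ \mu(C_N^2)/\xi\big).$$

\emph{Triples with $p_N(C)<\Delta^3/(\xi N)$.}
Fix $b$, $C$, and $N$, and consider the graph formed by the possible $y$.
Each $y$ determines $a$, and each $a$ arises from at most $2K$ edges.
Adjacent edges give trapezoids that share two points.
So the points $a$ that come from edges within two steps of $y$ all lie in $B(y,s)$, and there are at most $4KN$ such edges.
Hence no subgraph has minimum degree more than $2\sqrt{KN}$, and there are $O(\sqrt{KN}\,p_N(C)n)$ edges.
Also, each first endpoint has degree at most $2N$, so there are at most $2N\xi^3n$ edges.
Use the first bound for $N\ge\xi^{-2}$ and the second otherwise.
Summing over $N$ gives $O(\Delta^3\sqrt K\,n)$ edges.
Each trapezoid has weight at most $\Delta/(n^2K^{0.8})$, and the choices of $(b,C)$ have measure $O(\xi nt)$.
The total is $o(\xi t)$.

\emph{The other triples.}
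For each $C$, take the least $N$ with $p_N(C)\ge\Delta^3/(\xi N)$.
Put $p=p_N(C)$ and $C^*=C_N^1\cup C_N^2$.
All remaining triples have $y\in C_N^1\times C_N^2$.
Since $\mu(C_N^1)\le\min(p,\eta\xi^3)$, (\ref{eq:rect}) gives $\nu(C_N^1\times C_N^2)\le\eps'\xi p/2$ for small $\eta$.
So, on the side that attains $p$, edges of $E(N)$ of weight at least $\eps'\xi p/2$ leave $C$.
Lemma \ref{lem:sieve}, applied to $E$ and to its reverse, gives
\begin{equation}\label{eq:p2}
\int p^2\,dC\lesssim_{\kappa,\eps'}t.
\end{equation}

Bundles with a proportion less than $1/A$ of their pairs in $C^*$ contribute $O(A^{-1/3}\xi t)$.
So we may assume that $|C^*|\ge K^{0.8}$, and then at most $2/\theta$ circles are heavy for $C^*$.
If a bundle has a pair on one of them, its reflection preserves that circle, and $a$ lies on the concentric circle (or parallel line) through $b$.
By Lemma \ref{lem:good}(i), this leaves at most $2\theta n$ choices of $a$ for each $(b,C)$, and the contribution is $o(\xi t)$.

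In the other bundles, the possible $y$ have total weight $O(\mu(C^*)^2)=O(p^2)$, by (\ref{eq:extremal}).
Their weight is also at most $\Delta\xi p^2$.
For a given cell, the condition in the definition of $f_v$ holds for a proportion $O(\eta\xi+K^{-0.8})$ of the pairs $x$ of each bundle.
So the contribution is $O((\eta+o(1))\xi\int p^2\,dC)$.
By (\ref{eq:p2}), this is small enough when $\eta$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

\noindent{\bf Finding one scale.}

\begin{lemma}\label{lem:scale}
Along a subsequence, there are numbers $t\ge1$ and a regular $(\mu,\nu)$ supported on pairs with $t/2<r(x)\le t$.
\end{lemma}
\begin{proof}
Suppose first that, for suitable $t$, the set $E$ of such pairs has $\nu_0$-measure bounded below.
Put $\gamma'=(\log\log A)^{-1/2}$, and choose $S$ to maximize $\nu_0(E\cap S^2)/\mu_0(S)^{2-\gamma'}$.
By (\ref{eq:upper}), $\mu_0(S)\ge e^{-O(1/\gamma')}\ge1/\log A$.
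Maximality gives (\ref{eq:regular}) for the normalized restriction to $E\cap S^2$, and we are done.

So suppose that $\sup_t\nu_0\{t/2<r(x)\le t\}\to0$.
Let $(\mu,\nu)$ be the regular measure obtained from $(\mu_0,\nu_0)$.
Let $g$ be least with $\nu\{r(x)>g\}\le\eps_0$.
For a pair with $r(x)\ge g$, let $t(x)=2^jg$ be the least such number that is at least $r(x)$.
These pairs have measure at least $\eps_0$, and $j\to\infty$ for almost all of them.
Those that miss $X_g$ have measure at most $\eps_0^2+o(1)$.
Those that meet $X_g$ but are not in $E_{t(x)}$ have measure at most $\eps_0/50$, by the definition of $X_t$.
Keep the others, and write them as $x=(a,b)$ with $a\in X_g$.
By Lemmas \ref{lem:outlier} and \ref{lem:U}, we may assume that they lie in $X^*$, meet $U$, and have $2^j\lesssim L$.

We claim that almost all of them satisfy
\begin{equation}\label{eq:small}
\gc(x)+\pi(a)\le t(x)/j^{10}.
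\end{equation}
Fix $j$, and put $t=2^jg$ and $\eta=j^{-400}$.
By Proposition \ref{prop:gcd}, outside measure $O(\eta)$, the boxes with $\mu_t<\eta$ contribute $O(tj^{-16})$ on average.
By (\ref{eq:S3}), the other boxes have measure $O(t\eta^{-3})$, and those with $\mu_g\ge2^{-j/4}$ have measure $O(t2^{-j/4})$.
By (\ref{eq:rect}), a box with $\mu_g<2^{-j/4}$ contains $a$ with probability $O(2^{-j/5})$.
By (\ref{eq:S1}) and (\ref{eq:rect}), $\pi(a)\le t2^{-j/2}$ outside measure $O(2^{-j/3})$.
So (\ref{eq:small}) fails on measure $O(j^{-2})$ for each $j$, which proves the claim.

Let $x=(a,b)$ and $y=(c,d)$ be remaining pairs of one bundle.
By the ultrametric inequality,
$$|e_v(x)-\pi_v(b)|\le\gc_v(x)+\pi_v(a).$$
By (\ref{eq:reflect}), $e_v(x)-e_v(y)=\delta_v^1(x)-\delta_v^1(y)+O(\zeta_v)$, which has integral $O(1)$.
So $\pi(b)-\pi(d)=o(t(x)+t(y))$.
By Lemma \ref{lem:good}(ii), almost every $x$ has such a $y$ with $\rho(x,y)\ge\max(r(x),r(y))$.
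Then (\ref{eq:rho}) gives $\pi(b)\gtrsim t(x)$.
After discarding the exceptions, $\pi(b)=(1+o(1))\pi(d)$ within each bundle.

Sort the pairs into classes according to the number $T=2^Jg$ with $T/2<\pi(b)\le T$.
Then $J\to\infty$, and $J\lesssim\log L$ by (\ref{eq:frame}).
Each bundle meets at most two classes, so we may assume that each class contains a proportion at least $A^{-2/3}$ of each bundle it meets.
The classes have disjoint sets $Y$ of second endpoints.
So some class $E$ has $\nu(E)\gtrsim\mu(Y)+J^{-2}$.
Enlarge $Y$ if necessary so that $\xi=\mu(Y)$ satisfies $\xi\lesssim\nu(E)\le\xi$.
On $E$, the right side of (\ref{eq:small}) is $O(T/J^{10})$, and $\rho(x,y)\lesssim T$ within bundles.

The quantity $\delta_v^i(x)+\delta_v^i(y)-\delta_v^i(a,c)-\delta_v^i(b,d)$ is independent of $i$ up to $O(\zeta_v)$, and has integral zero.
Choose $i$ to attain $e_v(x)$. It also attains $e_v(y)$, up to $O(\zeta_v)$.
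So this quantity is at least
$$\min(\pi_v(b),\pi_v(d))-O\big(\gc_v(x)+\gc_v(y)+\pi_v(a)+\pi_v(c)+\zeta_v\big).$$
It follows that $\int\sh_v\,dv\lesssim T/J^{10}$.
Apply Lemma \ref{lem:poles} with $T$ in place of $t$ and $\eps=1/4$.
By (\ref{eq:S2}) at scale $g$, we have $\int m_v\,dv\lesssim gJ^{20}=o(T)$.
So the average of $\pi(b)$ is at most $T/4+o(T)$, a contradiction.
\end{proof}

\medskip\noindent{\bf Bundles are equidistributed.}
Take $(\mu,\nu)$ and $t$ from Lemma \ref{lem:scale}, and put $g=t$.
Now $\mu(X_t)=1-o(1)$.
After deleting measure $o(1)$, all pairs lie in $E_t$ and meet $U$, and Proposition \ref{prop:gcd} holds for all dyadic $\eta$ at once.
By that proposition, (\ref{eq:S1}), and (\ref{eq:S3}), the variable $(\gc(x)+\pi(a)+\pi(b))/t$ has bounded mean.
Passing to a subsequence and deleting the pairs where it exceeds a slowly growing bound, we may assume that it is uniformly integrable.
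Expectations below refer to a random trapezoid.

Call a set \emph{$\eta$-small} if its $\mu_t$-measure is less than $\eta$, \emph{$\eta$-large} if its complement is $\eta$-small, and \emph{$\eta$-balanced} otherwise.
Let $b_v^\eta$ be the measure of the $\eta$-balanced cells at $v$, plus $1$ if $v$ is archimedean.
By (\ref{eq:S1}) and (\ref{eq:S2}), $\int b_v^\eta\,dv\lesssim_\eta t$.
Call a nonnegative function $f_v(x,y)$ \emph{tame} if
$$\lim_{\eta\to0}\ \limsup_{A\to\infty}\ \frac1t\,\EE\int(f_v-b_v^\eta/\eta)^+dv=0.$$
Sums and conditional expectations of tame functions are tame.
A tame function contributes at most $\eps t$ on any event whose probability is sufficiently small at every place.
By (\ref{eq:rect}), the following \emph{rare event} has probability $O(\eta^{0.9})$ at every place: $x$ or $y$ lies in an $\eta$-small cell, or has a point outside an $\eta$-large cell.

The functions $\zeta_v$ and $\gc_v(x)$ are tame, the second by Proposition \ref{prop:gcd}.
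So are the \emph{double poles} $\min(\pi_v^i(a),\pi_v^{i'}(b))$.
Indeed, at radii more than $b_v^\eta$ above $R_v^i$ and $R_v^{i'}$ the central cells are $\eta$-large, and (\ref{eq:rect}) and (\ref{eq:S1}) bound this part by $O(\eta^{0.9}t)$.

Let $\chi$ be the indicator of a cell $C$. By (\ref{eq:product}), every trapezoid satisfies
\begin{equation}\label{eq:identity}
\int\big(\chi(a)\chi(c)+\chi(b)\chi(d)-\chi(a)\chi(b)-\chi(c)\chi(d)\big)\,dC=0.
\end{equation}
The integrand is $1$ if $C$ separates $\{a,c\}$ from $\{b,d\}$, is $-1$ if $C$ separates $x$ from $y$, and is $0$ otherwise.
Let $I_v^+$ and $I_v^-$ be the measures of these two kinds of cells at $v$.

We claim that $I_v^-$ is tame.
The cells that contain $x$ and avoid $y$ have radii in an interval starting at $\delta_v^i(x)$.
By (\ref{eq:reflect}), its length is independent of $i$ up to $O(\zeta_v)$.
Choose $i$ to attain $e_v(x)$.
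The part below $R_v^i$ has length at most $\gc_v(x)$.
At larger radii, $x$ or $y$ lies entirely outside the central cell, which is a double pole.
This proves the claim.
Unbalanced cells contribute to $I_v^-$ only on the rare event, so they contribute at most $\eps t$ when $\eta$ is small.

Let $q$ be the uniform measure on the endpoints of the pairs of the random bundle that lie in the support of $\nu$.
It is invariant under the reflection $\sigma$.
For any cell, the expected integrand in (\ref{eq:identity}) is
$$2\EE q(C)^2-2\nu(C\times C)+o(1)\ge2\EE(q(C)-\mu(C))^2-o(1),$$
by (\ref{eq:regular}).
Use this for the $\eta$-balanced cells, and let $\eta\to0$.
We conclude that $I_v^+$ is tame, and that, for every fixed $\eta$,
\begin{equation}\label{eq:variance}
\int_{\eta\text{-balanced}}\EE(q(C)-\mu(C))^2\,dC=o(t).
\end{equation}
After passing to a subsequence, either $t\to\infty$ or $t$ is bounded.

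\medskip\noindent{\bf Unbounded heights.}
Suppose that $t\to\infty$.
A central cell that omits $b$ and $d$ either is counted by $I_v^+$ or gives a double pole.
By symmetry, $\sh_v$ is tame.
Given $\eps$, let $E$ consist of the pairs with $\gc(x)+\pi(a)+\pi(b)\le\Lambda t$, in bundles where these are the majority.
By uniform integrability, for large fixed $\Lambda$ the other pairs contribute at most $\eps t$ to $\EE\pi(b)$.
By (\ref{eq:rho}), Lemma \ref{lem:poles} applies to $E$ with $Y=S$.
Hence $\pi_v(b)$ is tame.

Let $D_v=|\delta_v^1(a,c)-\delta_v^1(b,d)|$, and let $d_v$ be the largest value of $\delta_v^1$ on the four points. Then
$$D_v\le2d_v-\delta_v^1(a,c)-\delta_v^1(b,d)\le(d_v-\delta_v^1(x))+(d_v-\delta_v^1(y))+I_v^+.$$
By (\ref{eq:diamlocal}), $D_v$ is tame.

Next put $k_v=\log|u|_v-R_v^1+R_v^2$, where $u$ is the linear coefficient of $\sigma$.
Define $R_v^i(q)$ like $R_v^i$, with $q$ in place of $\mu$.
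Since $\sigma$ preserves $q$, we have $R_v^1(q)-R_v^2(q)=\log|u|_v$, up to an error of integral $O(1)$ from the grids.
At each radius between $R_v^i(q)$ and $R_v^i$, some cell has $\tau$ between $q(C)$ and $\mu(C)$.
With probability $1-O(\eta^{0.9})$, no $\eta$-small cell has $q(C)\ge0.6$, and no $\eta$-large cell has $q(C)\le0.8$.
In that case the average of $|R_v^i(q)-R_v^i|$ over $\tau$ is at most $5$ times the integral of $|q(C)-\mu(C)|$ over the balanced cells at $v$.
By (\ref{eq:variance}) and the tameness of $D_v$,
\begin{equation}\label{eq:k}
\EE\int\min(|k_v|,D_v)\,dv=o(t).
\end{equation}

We also claim that
\begin{equation}\label{eq:e}
\EE\int\big(e_v(a,c)-e_v(a,b)\big)\,dv\le o(t).
\end{equation}
The left side is the integral of $\Pr(a,b\in P)-\Pr(a,c\in P)$ over the classes $P$ of the relations $e_v\le r$, for $r\in\mathbb R$.
The $\eta$-balanced classes have measure $O_\eta(t)$, and there the integrand is at most $o(1)$, by (\ref{eq:regular}).
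For small classes it is at most $\Pr(a,b\in P)$, and for large classes it is at most $\Pr(a,b\notin P)$.
These terms are bounded by $\gc_v(x)$ and double poles, on an event of probability $O(\eta^{0.9})$.
This proves (\ref{eq:e}).

Finally, write $\ell^i=\delta_v^i-R_v^i$, and consider
$$F(k)=\max\big(\ell^1(a,c),\ell^2(a,c)+k\big)-\max\big(\ell^1(a,b),\ell^2(a,b)+k\big).$$
This function is $1$-Lipschitz, and by (\ref{eq:reflect}) its total variation is $D_v+O(\zeta_v)$.
The value $F(0)$ is the integrand in (\ref{eq:e}), and
$$F(k_v)=\max\big(\delta_v^1(a,c),\delta_v^1(b,d)\big)-\delta_v^1(a,b)+O(\zeta_v).$$
The integral of $F(k_v)$ is $h((a-c)/(b-d))+O(1)$.
By (\ref{eq:k}) and (\ref{eq:e}), this height is $o(t)$ for almost all trapezoids.
By symmetry, so is $h((a-d)/(b-c))$.

Normalize so that $a=0$ and $b=1$. Then $d=1-\bar c$.
We have shown that $\omega_1=\bar c/c$ and $\omega_2=(1-\bar c)/(1-c)$ have height $o(t)$.
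If $c$ is not real, then $c=(1-\omega_2)/(\omega_1-\omega_2)$, and so $\rho(x,y)=o(t)$.
But $\rho(x,y)>t/2$ for almost all trapezoids, by Lemma \ref{lem:good}(ii).
So almost all trapezoids are collinear, and almost all pairs lie on lines with between $K^{0.8}$ and $\theta n$ points.
By the Szemer\'edi--Trotter theorem, such pairs have measure $O(\Delta(K^{-0.8}+\theta))=o(1)$.
This is a contradiction.

\medskip\noindent{\bf Bounded heights.}
Suppose that $t$ is bounded.
Here $v$ denotes an archimedean place in the usual sense, and we average over its grids.
By Markov's inequality, there is a set $V$ of such places, of weight at least $0.99$, on which the local integrals in (\ref{eq:S1}) and the averages of $b_v^\eta$ are uniformly bounded, and the local integrals in (\ref{eq:variance}) tend to zero uniformly, for each fixed $\eta$.
At each $v\in V$, apply an affine map to each coordinate so that the unit disc is a smallest disc of $\mu$-measure at least $0.9$.

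Take any sequence of places from $V$, and view $\mu$ as a measure on $\mathbb C^2$.
These measures are tight, by (\ref{eq:S1}).
Pass to a weak limit $\mu_\infty$, with marginals $\mu^1,\mu^2$.
The marginals have no atoms, since a disc of radius $e^{-s}$ and measure $2\eta$ makes the average of $b_v^\eta$ at least $\Omega(s)$.
By (\ref{eq:variance}), the marginals of $q$ converge in probability to $\mu^1$ and $\mu^2$.

The affine map $w\mapsto uw+u'$ given by $\sigma$ carries the second marginal of $q$ to the first.
So these random maps are tight, and their limits carry $\mu^2$ to $\mu^1$.
The affine maps that preserve $\mu^1$ form a compact group, which fixes a point $z_0$.
Hence all the limit maps have the form $w\mapsto z_0+u(w-w_0)$, with the same $w_0$.
For a limiting pair, this means that $b^1-z_0=u(a^2-w_0)$ and $a^1-z_0=u(b^2-w_0)$.
So the function $(z-z_0)(w-w_0)$ almost surely takes the same value at $a$ and $b$.
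If it were not constant, a suitable union $T$ of its level sets would have $\nu(T\times T)\to\mu_\infty(T)\in(0,1)$, contradicting (\ref{eq:regular}).
Therefore, for $v\in V$, almost all points are within $o(1)$ of a curve $\alpha_0+\alpha_1z+\alpha_2w+\alpha_3zw=0$ that depends only on $v$, uniformly in $v$.

It follows that there is a constant $\Lambda$ for which pairs of total measure at least $0.99$ have the following property.
At archimedean places of total weight at least $0.98$, both points are within $o(1)$ of this curve, their coordinates are at most $\Lambda$, and they differ by at least $1/\Lambda$ in each coordinate.
Take four such pairs $(a_j,b_j)$ from one block of Lemma \ref{lem:blocks}, with $p=1/2$.
The number
$$\frac{\det\big(1,\ b_j,\ \bar b_j,\ b_j\bar b_j\big)_{j=1}^4}{(a_1-b_1)^2(\bar a_1-\bar b_1)^2}$$
is unchanged by affine maps of the two coordinates.
It has bounded height, because the block has bounded radius.
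It is $o(1)$ at places of total weight at least $0.92$.
By the product formula, it is zero.
So, in each block, the second endpoints of these pairs lie on one circle.

The pairs with $b\in U$ have measure at least $1/2-o(1)$.
But Lemma \ref{lem:blocks} says that one circle per block can account for measure only $O(1/\Delta)$.
This contradiction proves Proposition \ref{prop:main}, and with it Theorems \ref{thm:main} and \ref{thm:rich}. \qed

\end{document}
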